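\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{que}{Question}[section]
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem*{notation}{Notation}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}

\title[Non-vanishing of structure coefficients in positive genus]{Non-vanishing of the structure coefficients of the center of the symmetric group algebra and Zieve's conjecture in positive genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Take partitions of $n$ which satisfy the Riemann--Hurwitz relation with a genus $g\geq1$. We study when the product of the corresponding conjugacy classes of $\mathcal S_n$ contains a transitive factorisation of the identity. This is the Hurwitz existence problem in positive genus.

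We solve it for all large odd $n$: there is one exception if $3$ divides $n$, and none otherwise. For all large $n$, we show that the factorisation exists if each partition has coprime parts. This proves Zieve's conjecture in positive genus, apart from finitely many degrees.
\end{abstract}
\maketitle

\section{Introduction}

The class sums $\mathbf C_\lambda$, $\lambda\vdash n$, are a basis of $Z(\mathbb C[\mathcal S_n])$, and they multiply as $\mathbf C_\lambda\mathbf C_\mu=\sum_\nu c_{\lambda\mu}^\nu\mathbf C_\nu$. The first thing one would like to know about the integer $c_{\lambda\mu}^\nu$ is whether it is zero. The character formula, being a signed sum, rarely decides this.

\subsection{Background}

Farahat and Higman \cite{FH} showed that these coefficients vary polynomially when parts equal to $1$ are added. Tout \cite{T} extended this to a family of double-class algebras, and stressed how little is known about the coefficients themselves. Positive formulas exist in special cases, for instance when one class consists of long cycles \cite{GS}.

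The coefficient $c_{\lambda\mu}^\nu$ counts covers of the sphere with three branch points. Deciding when a connected cover with given ramification exists is a problem going back to Hurwitz; see the survey \cite{Pe}. Edmonds, Kulkarni and Stong \cite{EKS} proved existence when $n\neq4$ and $g\geq(n-1)/2$. The case of a partition with two parts was completed by Baroni and Petronio \cite{BP}. Many infinite families of exceptions are known, in genus one as well as in genus zero; see \cite{Pa}.

Two conjectures have guided the subject. The first, from \cite{EKS}, says that there is no exception in prime degree. It was recently proved by Song, Wen and Zhang \cite{SWZ}. The second, due to Zieve, is stronger and concerns all degrees. It says that partitions $\pi_1,\dots,\pi_r$ obeying the Riemann--Hurwitz relation come from a cover if
\[
\gcd(\pi_i)=1\ \text{ for all } i\qquad\text{and}\qquad\sum_i\Bigl(1-\frac1{\operatorname{lcm}(\pi_i)}\Bigr)\neq2.
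\]
It was reduced to $r=3$ in \cite{LSXYZ}.

\subsection{Our results}

We prove Zieve's conjecture in positive genus for all large $n$. We only need the numbers $\gcd(\pi_i)$ to be prime to $30$. For large odd $n$ we need no hypothesis, and we find all the exceptions of positive genus. Most of the work concerns genus one, where the divisibility of the parts matters.

The proof passes from degree $n$ to degree $n-p$, for a prime $p$ of our choice. We build by hand a cover of degree $n-p$, a few of whose ramification indices are allowed to be wrong. We then complete it by attaching a $p$-adic deformation of the Frobenius map.

This second step comes from the theory of stable reduction of covers. Lifting from a deformation datum and its tails is due to Wewers \cite{W}, and deformation data are also used in \cite{SWZ}. The differentials of Lemma \ref{tail} were studied in \cite{He,BWZ}. Lemma \ref{circle} is a variant of the binomial normal form of Brezner and Temkin \cite{BT}. We prove the versions that we need.

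\subsection{Further work}

We do not prove Zieve's conjecture in genus zero. Our lower bound on $n$ comes from theorems on primes and is not explicit. Section \ref{open} comments on what remains.

\section{General framework: Definitions and main theorems}

\subsection{Hypotheses and definitions}

For $\pi\vdash n$, let $\ell(\pi)$ be the number of parts and $v(\pi)=n-\ell(\pi)$. A \textit{passport} of degree $n$ and genus $g\geq0$ is an unordered list of partitions $\pi_1,\dots,\pi_r$ of $n$ with $\sum v(\pi_i)=2n-2+2g$. Partitions $(1^n)$ may be added or dropped. The passport is \textit{realizable} if there are permutations of types $\pi_i$ with product $1$ which generate a transitive group. Equivalently, it is the ramification of a connected cover of $\PP$.

A \textit{triple} is a passport $(\lambda,\mu,\nu)$. It satisfies
\begin{equation}\label{euler}
\ell(\lambda)+\ell(\mu)+\ell(\nu)=n+2-2g.
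\end{equation}
For a cover of $\PP$, the points above $0,1,\infty$ are the \textit{vertices} of \textit{colour} $\lambda,\mu,\nu$ respectively. The \textit{size} of a vertex is its ramification index. A \textit{leaf} is a vertex, or a part, of size $1$.

\begin{definition}
A \textit{partial cover} for the triple $(\lambda,\mu,\nu)$ is a cover $Y\to\PP$ of degree $k\geq1$, unbranched outside $\{0,1,\infty\}$ and possibly disconnected, some of whose vertices are declared \textit{free}. We require that:
\begin{enumerate}
\item every component of $Y$ has a free vertex;
\item in each colour, the sizes of the other vertices form a sub-multiset of the corresponding partition.
\end{enumerate}
Its \textit{cost} is the number of free vertices minus $\chi(Y)/2$.
\end{definition}

The cost is additive over components. A sphere with one free vertex costs $0$. A sphere with two free vertices, or a torus with one, costs $1$.

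\subsection{Main theorems}

For $n=3j\geq6$, let $E_n=\bigl((3^j),(3^j),(4,2,3^{j-2})\bigr)$, a triple of genus one. It is well known not to be realizable. Indeed, the pull-back of $dz^3/(z^2(z-1)^2)$ would have a single simple zero and a single simple pole on an elliptic curve.

\begin{theorem}\label{main}
There is an integer $n_0$ such that the following holds for every passport of degree $n\geq n_0$ and genus $g\geq1$.
\begin{enumerate}
\item[(a)] If $\gcd(\pi_i)$ is prime to $30$ for every $i$, the passport is realizable.
\item[(b)] If $n$ is odd, the passport is realizable if and only if it is not $E_n$.
\end{enumerate}
\end{theorem}
\begin{proof}
This is the object of Section \ref{appl}.
\end{proof}

\begin{cor}
Let $n\geq n_0$, and let $\lambda,\mu,\nu\vdash n$ have $\ell\leq n$ parts in total. Suppose that $n$ is odd, or that each of the three partitions has gcd prime to $30$. Then $c_{\lambda\mu}^\nu\neq0$ if and only if $\ell\equiv n\pmod 2$ and $(\lambda,\mu,\nu)\neq E_n$.
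\end{cor}
\begin{proof}
The sign character forces the congruence. In a possibly disconnected cover of type $E_n$, every component has degree divisible by $3$. Hence the vertices of sizes $4$ and $2$ lie on one component, of some type $E_m$, which is impossible. The rest is Theorem \ref{main}.
\end{proof}

Our tool is the following completion theorem.

\begin{theorem}\label{compl}
Suppose that a triple of degree $n$ and genus $g$ has a partial cover of degree $k<n/2$ and of cost at most $g$. If $p=n-k$ is prime and is not a part of the triple, then the triple is realizable.
\end{theorem}
\begin{proof}
This is the object of Section \ref{pf}.
\end{proof}

\section{The local pieces}

We begin with two lemmas in characteristic $p$.

\begin{lem}\label{tail}
Let $m_1,\dots,m_e\in\mathbb F_p$, $e\geq2$, have sum zero, and suppose that no proper non-empty subfamily has sum zero. Then there are distinct $a_i\in\Fb$ and $c\neq0$ with
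\[
\sum_i\frac{m_i}{t-a_i}=\frac{c}{\prod_i(t-a_i)}.
\]
\end{lem}
\begin{proof}
Put $a_e=0$. The $e-2$ homogeneous equations $\sum m_ia_i^j=0$, $1\leq j\leq e-2$, have a non-zero solution in the other $e-1$ unknowns. The equation also holds for $j=0$. Group together the equal $a_i$. There are at least two groups, so the $m_i$ of each group have a non-zero sum. By Vandermonde there must be $e$ groups. The left-hand side is therefore non-zero, and it is $O(t^{-e})$ at infinity.
\end{proof}

\begin{lem}\label{centre}
Let $e_0,e_1,N_1,\dots,N_M\geq2$ have sum $d\leq p$, where $M\geq0$. There are distinct $u_1,\dots,u_M\in\Fb\setminus\{0,1\}$, a constant $c\neq0$, and a rational function $\phi$ with poles in $\{0,1,\infty,u_1,\dots,u_M\}$, such that
\begin{equation}\label{eta}
x^{p-1}+\phi'(x)=c\,x^{p-e_0}(x-1)^{p-e_1}\prod_i(x-u_i)^{-N_i}.
\end{equation}
\end{lem}
\begin{proof}
Let $I$ be the linear form $x^j\mapsto1/(j+1)$ on polynomials of degree at most $p-2$. For points $(u_i:v_i)\in\PP$, put
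\[
W=x^{e_0-1}(x-1)^{e_1-1}\prod_i(v_ix-u_i)^{N_i-1},\qquad w=\deg W\leq d-M-2.
\]
The $M$ expressions $I(x^jW)$, $0\leq j<M$, are sections of an ample line bundle on $(\PP)^M$. We may therefore choose a common zero.

Let $L=\sum_{j=1}^{p-1}x^{-j}/j$. For $0\leq j<M$, the coefficient of $x^{-j-1}$ in $WL$ is $I(x^jW)=0$. So $L-A/W=O(x^{-w-M-1})$, where $A$ is the polynomial part of $WL$. Since $L'=-1/(x(x-1))+O(x^{-p-1})$, we get
\[
\omega:=\frac1{x(x-1)}+\Bigl(\frac AW\Bigr)'=O(x^{-w-M-2}).
\]
The function $\omega$ is non-zero, as it has a residue at $0$. If $W$ has $M'$ distinct roots outside $\{0,1\}$, then $\omega$ has a denominator of degree $w+M'+2$. Hence $M'\geq M$. So the points $(u_i:v_i)$ are finite, distinct and different from $0,1$. Taking $v_i=1$, we have
\[
\omega=c\,x^{-e_0}(x-1)^{-e_1}\prod_i(x-u_i)^{-N_i}.
\]
Multiply by $(x(x-1))^p$. We have $(x(x-1))^{p-1}=x^{p-1}+x^p+\dots+x^{2p-2}$, and all these terms but the first are derivatives. This gives \eqref{eta}.
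\end{proof}

\begin{notation}
We now work with rigid analytic spaces over $\mathbb C_p$, all radii being in $p^{\mathbb Q}$. We write $f_1\sim f_2$ if $|f_1/f_2-1|<1$ on the domain considered. A function $f$ on the circle $|t|=R$ has \textit{type} $(h,\delta)$ if
\[
f\sim t^p,\qquad f'\sim c\,t^{p-1-h},\qquad p\nmid h,\qquad |p|<\delta=|c|R^{-h}<1.
\]
Such a function is an \'etale cover of degree $p$ of the circle $|z|=R^p$.
\end{notation}

\begin{lem}\label{circle}
If $f_1$ and $f_2$ have the same type, there are a constant $\zeta$ and isomorphisms of circles $\alpha\sim\zeta t$ and $\beta\sim\zeta^pz$ with $\beta\circ f_1=f_2\circ\alpha$.
\end{lem}
\begin{proof}
Rescale so that $R=1$, and put $m=p-h$. Scaling by a unit $\zeta$ multiplies $c$ by $\zeta^{-h}$, which can be any unit. So it is enough to transform a given $f$ into $t^p+bt^m$, where $b=c/m$.

We use the sup norm. If $\|G-z\|<1$, then $G$ is an automorphism of the unit circle, and $G^{-1}-z$ is Lipschitz with constant $\|G-z\|$. Hence, for $\|\xi\|<1$,
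\begin{equation}\label{lip}
G^{-1}\bigl(G(t^p)+\xi\bigr)=t^p+\xi+O\bigl(\|G-z\|\,\|\xi\|\bigr),
\end{equation}
where $O(s)$ means a function of norm at most $s$. Collect the terms of $f$ with exponent divisible by $p$ into $G(t^p)$, and apply \eqref{lip}. We may thus assume that $f=t^p+b(t^m+\varepsilon)$ with $s=\|\varepsilon\|<1$.

Put $\eta=-\varepsilon/(mt^m)$, and let $\eta^*$ be obtained by raising the coefficients of $\eta$ to the power $p$. With $G=z(1+\eta^*(z))$, we have
\[
f\bigl(t(1+\eta)\bigr)=G(t^p)+bt^m+O(|p|s)+O(|b|s^2).
\]
As $\|G-z\|=s^p$, applying \eqref{lip} again replaces $s$ by at most $s\max(s,|p/b|)$. We iterate. The successive changes of coordinates tend to the identity, so their composites converge.
\end{proof}

\section{Proof of the completion theorem}\label{pf}

Call a part of the triple \textit{remaining} if it is not used by a non-free vertex. For $b\in\{0,1,\infty\}$, let $e_b$ be the number of remaining parts plus the number of free vertices in that colour. The curve $Y$ has $k+\chi(Y)$ vertices, so \eqref{euler} gives
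\[
e_0+e_1+e_\infty=p+2-2(g-\text{cost}).
\]

\textit{Step 1: removing coincidences.} We allow $Y$ to have $M$ auxiliary branch points. Above the $i$-th there is one \textit{marked} point, of index $\rho_i\geq1$, and no other ramification. Start with $g-\text{cost}$ marked points of index $1$. Then
\begin{equation}\label{bal}
e_0+e_1+e_\infty+\sum_{i=1}^M(\rho_i+1)=p+2.
\end{equation}

A \textit{coincidence} is a non-empty set $J$ of free vertices and a set $S$ of remaining parts, all of one colour, with the same total size $m$. Take a minimal one. Number the sheets so that the monodromy cycles of $J$ are consecutive increasing intervals of $\{1,\dots,m\}$, and let $\sigma_J$ be their product. Define $\sigma_S$ in the same way from $S$.

Each of $\sigma_J,\sigma_S$ equals $(1\,2\cdots m)$ times a cycle on the right endpoints of its intervals. By minimality, $m$ is the only common endpoint. So $\sigma_S^{-1}\sigma_J$ is a cycle of length $\rho=|J|+|S|-1$, and it meets every cycle of $J$. Replace $\sigma_J$ by $\sigma_S$, whose cycles are not free, and add an auxiliary branch point with monodromy $\sigma_S^{-1}\sigma_J$. This preserves \eqref{bal}, and every component still has a free vertex or a marked point. Repeat until there is no coincidence.

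In each colour, list the remaining parts and the opposites of the sizes of the free vertices, as $m_1,\dots,m_{e_b}$. Their sum is $p$, and $e_b\geq2$ because $p$ is not a part. Since $k<p$, all sub-sums lie strictly between $-p$ and $2p$. So if a proper non-empty sub-sum were divisible by $p$, it or its complement would be a coincidence. Lemma \ref{tail} therefore applies.

By \eqref{bal}, Lemma \ref{centre} applies with $N_i=\rho_i+1$. Let $\mathcal B=\{0,1,\infty,u_1,\dots,u_M\}$. Lift its points to $x_b\in\PP(\mathbb C_p)$, keeping $0,1,\infty$, and put $y_b=x_b^p$. We use the coordinates $t=x-x_b$ and $z=y-y_b$ at $b$, or $t=1/x$ and $z=1/y$ at $\infty$. Put $h_b=e_b-1$ for $b=0,1,\infty$, and $h_{u_i}=p+\rho_i$. These are positive and prime to $p$.

Fix radii $r<1<s$ close enough to $1$. Let $U$ be the $y$-line minus the open discs $|z|<r^p$ around the $y_b$.

\textit{Step 2: the tame part.} Identify $\mathbb C_p$ with $\mathbb C$, and use Riemann's existence theorem to realize $Y$ with branch points $y_b$. These points have distinct reductions, and the monodromy group has order prime to $p$ since $k<p$. So the cover has good reduction. By Abhyankar's lemma, above the residue disc of $y_b$ it is a disjoint union of Kummer covers $w^j=z$, one for each point of index $j$ above $y_b$; see \cite[Exp.~XIII]{SGA}. We keep its restriction $Y_U$ to $U$.

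\textit{Step 3: the Frobenius part.} Lift the partial fraction expansion of $\phi$, with poles among the $x_b$, and put $F=x^p+p\phi$. Let $V$ be the $x$-line minus the discs $|t|<r$. For every $b$, we have $z\circ F\sim t^p$ on $V$ and slightly beyond it. So $V$ is a connected component of $F^{-1}(U)$, finite of degree $p$ over $U$.

The reduction of $F'/p$ is \eqref{eta}. Hence the finitely many zeros of $F'$ lie in the residue discs of $\mathcal B$, and $V\to U$ is \'etale for $r$ close to $1$. Moreover, $z\circ F$ has type $(h_b,|p|r^{-h_b})$ on the circle $|t|=r$. For finite $b$ this is because \eqref{eta} has order $p-1-h_b$ at $b$. At infinity, \eqref{eta} has degree $p-2+e_\infty$ by \eqref{bal}, so $d(1/F)/dt=x^2F'/F^2$ has leading exponent $p-e_\infty$, as required.

\textit{Step 4: the discs.} For $b=0,1,\infty$, lift the $a_i$ of Lemma \ref{tail} and put $R_b=\prod(t-a_i)^{m_i}$. For $b=u_i$, put $R_b=t^p+t^{-\rho_i}$. Let $D_b$ be the disc $|z|\leq s^p$ and $W_b=R_b^{-1}(D_b)$.

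Then $W_b$ is the disc $|t|\leq s$ minus one open disc around each finite pole of $R_b$. On the boundary of the disc around a pole $a$ of order $j$, we have $R_b\sim c(t-a)^{-j}$, which is a Kummer cover of degree $j$. On the circle $|t|=s$, the function $R_b$ has type $(h_b,s^{-h_b})$. For $b=0,1,\infty$, this holds because the numerator of $R_b'/R_b$ reduces to a non-zero constant. For the same reason, $W_b\to D_b$ is then branched only above $z=0$, where the indices are the remaining parts. For $b=u_i$ it is \'etale.

\textit{Step 5: patching.} Define $s_b>s$ by $s_b^{-h_b}=|p|r^{-h_b}$. The map $z=t^p+t^{p-h_b}$ makes the annulus $C_b=\{s\leq|t|\leq s_b\}$ an \'etale cover of $A_b=\{s^p\leq|z|\leq s_b^p\}$. Its types on the two boundary circles are those found in Steps 3 and 4.

By Lemma \ref{circle}, we can glue $V$, the $C_b$ and the $W_b$ along circles, above a gluing of $U$, the $A_b$ and the $D_b$. The glued base has a formal model whose special fibre is a tree of projective lines. So it is a smooth proper curve of genus zero \cite{FP}.

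The pull-back of a Kummer cover of degree prime to $p$ by a map $\beta\sim cz$ is again a Kummer cover. So each boundary circle of $Y_U$ can be continued by a Kummer annulus above $A_b$. If the circle surrounds a free vertex or a marked point, we glue the other end of the annulus to the corresponding inner circle of $W_b$. Otherwise we close it with the Kummer disc above $D_b$.

We obtain a finite cover of $\PP$, which is algebraic by rigid GAGA. It is branched only at the centres of $D_0,D_1,D_\infty$, with ramification $\lambda,\mu,\nu$. It is connected, because every $W_b$ is attached to $V$ and every component of $Y_U$ is attached to some $W_b$. \qed

\begin{rem}\label{tame}
The inequality $k<p$ was used for two facts only. First, the free vertices of each colour have total size less than $p$ after Step 1. Second, the monodromy group in Step 2 has order prime to $p$.
\end{rem}

We shall also use the following elementary fact, which expresses the existence of a bicoloured plane tree with given degrees.
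\begin{enumerate}
\item[(T)] If $\alpha,\beta\vdash m$ and $\ell(\alpha)+\ell(\beta)=m+1$, then $(\alpha,\beta,(m))$ is realizable.
\end{enumerate}

\begin{cor}\label{prime}
Let $q$ be a prime. Consider three partitions of $q$ with at least $q+2$ parts in total. Suppose that their parts are taken from $\lambda,\mu,\nu$ respectively, except for at most one free part in each of two colours. Then there is a connected partial cover of degree $q$ and cost at most $1$, whose non-free vertices come from these parts.
\end{cor}
\begin{proof}
Absorb parts of the two colours into the free parts, one at a time, until there are exactly $q+2$ parts. This gives a triple of prime degree and genus zero, which is realizable by \cite{SWZ}. This case also follows from the proof above with $Y$ empty and $M=0$, or from (T) if $q$ is a part.
\end{proof}

\section{Applications and results of non-vanishing}\label{appl}

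We deduce Theorem \ref{main} from the following statement.

\begin{prop}\label{triples}
A triple of large degree $n$ and positive genus is realizable in each of the following cases:
\begin{enumerate}
\item[(O)] $n$ is odd and the triple is not $E_n$;
\item[(E)] $n$ is even, and each partition with more than three parts has gcd prime to $30$.
\end{enumerate}
\end{prop}

\subsection{Reduction to three partitions}

\begin{lem}\label{merge}
Let $\alpha,\beta\neq(1^n)$ be partitions of $n\geq9$ with $t=n-v(\alpha)-v(\beta)\geq1$. Some product of permutations of types $\alpha$ and $\beta$ has a type $\gamma$ with $t$ parts. We can moreover arrange either one of the following:
\begin{enumerate}
\item $\gamma$ is not one of the partitions of $E_n$;
\item $\gcd(\gamma)$ is prime to $30$, provided $t\geq4$ and $\gcd(\alpha),\gcd(\beta)$ are prime to $30$.
\end{enumerate}
\end{lem}
\begin{proof}
For $t=1$ use (T). If $t\geq2$ and both partitions have a leaf, remove one from each and use the existence statement for $t-1$, which holds in all degrees. Then $\gamma$ has a leaf.

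Otherwise, say $\beta$ has no leaf. It has $v(\alpha)+t$ parts. Any $t-1$ of them have sum less than $n-2v(\alpha)$, and $\alpha$ has at least $n-2v(\alpha)$ leaves. Put these $t-1$ cycles on fixed points of the first permutation, and apply (T) to the rest. Then $\gamma$ consists of the chosen parts and of the sum of the others.

For (2), include parts not divisible by $2$, by $3$ and by $5$. For (1), choose the smallest parts. Then the last part of $\gamma$ is at least $5$, or else it is $4$ and all the other parts are $2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, given Proposition \ref{triples}]
We show by induction on the number $r\geq3$ of non-trivial partitions that a passport of large degree and positive genus satisfying (O) or (E) is realizable. Let $r\geq4$. If $v(\pi_i)+v(\pi_j)<n$ for some $i\neq j$, replace this pair by the $\gamma$ of Lemma \ref{merge}. This keeps the genus and the hypothesis, and a realization of the new passport gives one of the old.

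Otherwise we use \cite[\S\S4--5]{EKS}, noting that no $\pi_i$ is $(2^{n/2})$. It is shown there that if $v(\pi_1)+v(\pi_2)\geq n$, then some product has type $(n)$ or $(n-1,1)$, unless $\pi_1=\pi_2=(2^{n/2})$. Replacing $\pi_1,\pi_2$ by this type gives a passport, since $v(\pi_3)+v(\pi_4)\geq n$. It is also shown there that a passport containing $(n)$ or $(n-1,1)$ is realizable, unless $n=4$ or the other partitions are $(2^{n/2}),(2^{n/2})$.
\end{proof}

\subsection{Three geometries}\label{geom}

From now on, $(\lambda,\mu,\nu)$ is as in Proposition \ref{triples}. Put $t_j=\lfloor n(\log n)^{j-8}\rfloor$ for $0\leq j\leq7$. By the prime number theorem for progressions, every interval of length $t_0$ in $[0,n]$ contains many primes in each invertible class to a bounded modulus. All the primes $p$ used in Theorem \ref{compl} will exceed $n/3$, and there will always be many choices. So we can ignore the condition that $p$ is not a part.

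Two cases are immediate. Choose $1\leq k\leq t_0$ with $n-k$ prime, and let $\sigma$ be a $k$-cycle. The cover with monodromy $(\sigma,\sigma,\sigma^{-2})$ and all vertices free costs at most $k/2+2$. If some partition has $t_0$ leaves, the monodromy $(1,\sigma,\sigma^{-1})$ gives cost $1$. So we assume that
\[
g<t_0\qquad\text{and each partition has fewer than $t_0$ leaves.}
\]

Cut $\{1,\dots,|\pi|\}$ into intervals whose lengths are the parts of $\pi$ in increasing order. Let $a_\pi(t)$ be the length of the interval containing $t$. Put
\[
\tau(t)=(a_\lambda(t),a_\mu(t),a_\nu(t)),\qquad\kappa(t)=\frac1{a_\lambda(t)}+\frac1{a_\mu(t)}+\frac1{a_\nu(t)}-1.
\]
Then $\kappa$ is non-increasing and $\sum_t\kappa(t)=2-2g$. Also $\kappa\leq2$, and $\kappa\leq-1/42$ wherever $\kappa<0$. It follows that $\kappa(t_7)\geq0$. Up to the order of the colours, we are in one of three cases.

\begin{enumerate}
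\item \textit{Dihedral:} two partitions each have at least $t_3$ parts equal to $2$.
\item \textit{Euclidean:} case (1) fails and $\kappa(t_7)=0$. Then $\tau(t_7)$ is $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$. We have $\tau(t)=\tau(t_7)$ for all but $o(n)$ values of $t$.
\item \textit{Polyhedral:} case (1) fails and $\kappa(t_7)>0$. Then $\tau(t_4),\dots,\tau(t_7)$ are permutations of $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$, so two consecutive ones are equal. Hence $\tau=(2,3,c)$ on an interval $[A,B]=[t_j,t_{j+1}]$ with $4\leq j\leq6$.
\end{enumerate}

In cases (2) and (3), the entries of this value of $\tau$ are the \textit{orders} of the colours. A part or vertex is \textit{regular} if its size is the order of its colour. We write $\mu2$ for a part or vertex of colour $\mu$ and size $2$, and so on. Let $\theta:X\to\PP$ be the Galois cover with these orders, where $X$ is the plane or the sphere, and let $G$ be its group. We use two classical operations.

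\textit{Doubling.} Take a convex polygon in $X$ whose corners are vertices of $\theta$, a corner of order $a$ having angle $\pi x/a$ for some integer $x$. Its double is a sphere with holonomy in $G$. Composing the developing map with $\theta$ gives a cover of $\PP$. Its irregular vertices are the corners, with sizes $x$.

\textit{Grafting.} Take simple arcs with the same projection in two covers, joining vertices and otherwise avoiding them. Suppose that the second cover is a sphere and that its arc has distinct ends; the first arc may be a loop. Cut along both arcs and glue crosswise. The genus of the first cover is kept. The degrees add, the sizes of corresponding ends add, and the other vertices are unchanged.

\subsection{The dihedral case}

Let $\lambda,\mu$ have many parts $2$. We draw covers as bicoloured maps with $k$ edges. The $\lambda$-vertices are black, the $\mu$-vertices are white, and the $\nu$-vertices are the faces, of size half their perimeter.

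A path costs $2$, its ends and its face being free. A cycle, for $k$ even, costs $1$. This settles the cases where $g\geq2$ or $n$ is odd. Let $g=1$ and $n$ be even.

By \eqref{euler}, the sum of $x-2$ over the parts $x$ of $\lambda$ and $\mu$ equals $2\ell(\nu)$. If some partition has at most $n/40$ parts, we call it $\nu$. This identity then shows that the parts $2$ have total size at least $0.8n$ in each of $\lambda,\mu$.

By (E), each of $\lambda,\mu$ has at least two odd parts. Let $L=2u+1$ be the smallest of these odd parts, say in $\lambda$. If $L\geq3$, then
\begin{equation}\label{faces}
\ell(\nu)\geq2(L-2).
\end{equation}
Let $x_1\leq\dots\leq x_u$ be the smallest parts of $\nu$, and $T$ their sum.

A \textit{flower} is a plane map made of a black vertex of size $L$, with $u$ closed paths attached to it, and one path ending at a white leaf. All its other black and white vertices have size $2$. Its inner faces must have sizes $x_1,\dots,x_u$. The white leaf and the outer face are free, so it costs $1$.

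\textit{A flower with $k$ edges exists for every odd $k>T$ such that $k-T$ is not a partial sum $x_1+\dots+x_i$.} If $k>2T$, place closed paths of lengths $2x_i$ side by side, with the open path outside them. Otherwise write $k-T=x_1+\dots+x_{i-1}+j_i$ with $0<j_i<x_i$, and put $j_{l+1}=x_l-j_l$ for $i\leq l\leq u$. These numbers are positive. Place closed paths of lengths $2x_1,\dots,2x_{i-1},2j_i$ side by side. Inside the last one, nest closed paths of lengths $2j_{i+1},\dots,2j_u$. Put an open path of length $j_{u+1}$ in the innermost face; this length is odd because $k$ is.

\smallskip
\textit{First case: $\ell(\nu)\leq n/40$.} By \eqref{faces} we have $T\leq n/3$, unless $\lambda=\mu=(3,3,2,\dots,2)$ and $\nu$ has two parts, both larger than $n/3$. In that event, start from the hexagonal map on the torus with two faces. Each face is adjacent to itself and to the other. Subdividing edges adds $(1,1)$ or $(0,2)$ to the sizes of the faces, and this realizes the triple.

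Now let $T\leq n/3$. We look for a flower with $k=n-p\in[0.4n,0.45n]$. If there is none, then all the numbers $n-p-T$ are partial sums. They lie in an interval of length $n/20$ located beyond $n/15$, where the gaps $x_i$ between partial sums are at least $3$. The second half of this interval contains $\gg n/\log n$ of them. So the gaps in the first half are at most $\log^2n$. Hence one gap $c\in[3,\log^2n]$ is repeated along a subinterval of length $\gg n/\log^2n$. All primes in an interval of this length then lie in one class modulo $c$. This contradicts the Siegel--Walfisz theorem.

\smallskip
\textit{Second case: all three lengths exceed $n/40$.} Half of the parts of $\nu$ are at most $80$. If $L\leq t_2$, then $T=O(t_2)$, and a flower with $2T<k\leq2T+t_0$ will do. Let $L>t_2$. By \eqref{faces}, $L\leq n/4+O(t_0)$. Put
\[
N_\pi(t)=\sum_{i\leq t}\frac1{a_\pi(i)},\qquad f(t)=N_{\lambda\setminus L}(t-L)+N_\mu(t)+N_\nu(t)-t.
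\]
The functions $N_\pi$ are concave. We have $N_{\lambda\setminus L}(n-2L)\geq\ell(\lambda)-2$ and $N_\mu(n-2L)\geq\ell(\mu)-2$. With \eqref{euler}, this gives
\[
f(\lfloor0.49n\rfloor)\geq\frac L{n-2L}\bigl(0.98\,\ell(\mu)-0.02\,\ell(\lambda)\bigr)-O(1)\geq\frac L{100}.
\]
Let $t^*\leq0.49n$ be the first $t\geq L$ with $f(t)\geq t_1$. Since $f(L)\leq t_0$ and $f$ has slope at most $1/2$, we have $t^*\geq L+t_1$.

We claim that $a_{\lambda\setminus L}(t^*-L)$ is $2$ or $4$. Otherwise it is at least $6$. As $f$ increases at $t^*$, this forces $a_\mu(t^*)=a_\nu(t^*)=2$. Then $f(t)\geq N_{\lambda\setminus L}(t-L)$ for $t\leq t^*$, so $t^*-L\leq2t_1$. But the first $2t_3$ points of $\lambda$ lie in parts $2$, a contradiction.

Some $c\leq80$ occurs $\gg n$ times in $\nu$. Since $n$ is even, there is a prime $q\in[t^*-4t_0,t^*-3t_0]$ with $n-q$ prime to $2c$. In $\lambda$, take $L$ and the parts lying in the first $t^*-L$ points, and drop parts $2$ until the sum is $q$. In each of $\mu,\nu$, take the parts lying in the first $q$ points. Drop $O(t_0)$ of them, so that $t_0$ parts $\mu2$ and $t_0$ parts $\nu c$ are unused, and complete with a free part.

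We have taken $q+f(t^*)-O(t_0)\geq q+2$ parts. So Corollary \ref{prime} gives a partial cover of degree $q$ and cost at most $1$. Add copies of the sphere of type $((2^c),(2^c),(c,c))$, each of cost $0$, until $n-k$ is prime.

\subsection{The Euclidean case}

Let $d\in\{3,4,6\}$ be the largest order. Put $\mathcal O=\mathbb Z[e^{2\pi i/d}]$, and let $\chi$ be its quadratic character.

\begin{lem}\label{norm}
Let $N$ be large, $k_0\leq\log^3N$, and $\gcd(N-k_0,2dk_0)=1$. There are at least $\sqrt N$ integers $s\equiv1\pmod{2d}$ which are norms from $\mathcal O$, such that $N-k_0s$ is a prime larger than $3N/4$.
\end{lem}
\begin{proof}
Put $D=2dk_0^2$. By Assing, Blomer and Li \cite[Theorem 2.1]{ABL}, for $N/2\leq x\leq N$, invertible classes $c_0,d_0$ modulo $D$, and any $C>0$,
\[
\sum_{\substack{e\leq Q,\ (e,N)=1\\e\equiv c_0\,(D)}}\Bigl(\sum_{\substack{m\leq x,\ m\equiv N\,(e)\\m\equiv d_0\,(D)}}\Lambda(m)-\frac1{\varphi(eD)}\sum_{\substack{m\leq x\\(m,eD)=1}}\Lambda(m)\Bigr)\ll_C\frac N{\log^CN},
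\]
uniformly for $Q\leq\sqrt N$. Here $\Lambda$ is the von Mangoldt function.

Let $H=N/\log N$. Consider the primes $m\equiv N-k_0\pmod D$ in $(3N/4,3N/4+H]$, and put $s=(N-m)/k_0$. Then $s\equiv1\pmod{2dk_0}$ and $s$ is prime to $N$. Moreover, $\sqrt s$ lies in a fixed interval $(Q,Q']$ with $Q'/Q=1+O(1/\log N)$. As $\chi(s)=1$,
\[
\rho(s):=\sum_{e\mid s}\chi(e)\geq2\sum_{e\mid s,\ e\leq Q}\chi(e)-2\sum_{e\mid s,\ Q<e\leq Q'}1.
\]
Sum over $m$ with weight $\log m$, using the estimate above. Up to a negligible error, the right-hand side becomes
\[
(2+o(1))\frac H{\varphi(D)}\Bigl(\sum_{\substack{e\leq Q\\(e,ND)=1}}\frac{\chi(e)}{\varphi(e)}-\sum_{\substack{Q<e\leq Q'\\(e,ND)=1}}\frac1{\varphi(e)}\Bigr).
\]
The second sum is $O(\log\log N/\log N)$. Up to $O(Q^{-1/2})$, the first is the Euler product
\[
L(1,\chi)\prod_{l\mid ND}\Bigl(1-\frac{\chi(l)}l\Bigr)\prod_{l\nmid ND}\Bigl(1+\frac{\chi(l)}{l(l-1)}\Bigr)\gg\frac1{\log\log N}.
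\]
Finally $\rho(s)\ll N^{1/4}$, and $\rho(s)>0$ only if $s$ is a norm.
\end{proof}

Multiplication by a suitable element of $\mathcal O$ of norm $s\equiv1\pmod{2d}$ induces a Latt\`es map of $\PP=\mathbb C/G$. It has degree $s$ and fixes $0,1,\infty$ without ramification. Its other vertices are regular. Composing a partial cover with it multiplies the degree by $s$, and changes neither the irregular vertices nor the cost. Regular parts have total size $n-o(n)$ in each colour, so there are enough of them. By Lemma \ref{norm}:

\begin{enumerate}
\item[(S)] It suffices to find a \textit{seed}, that is, a partial cover of cost at most $g$ and degree $k_0\leq\log^3n$ with $\gcd(n-k_0,2dk_0)=1$.
\end{enumerate}

The \textit{curvature} of a part $x$ in a colour of order $a$ is the integer $d(1-x/a)$. Three partitions of $k$ with $\ell$ parts in all have total curvature $d(\ell-k)$. For the orders $(2,3,6)$ we use the following spheres.
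\[
\begin{array}{c|c|l|l}
&\text{degree}&\text{type}&\text{irregular vertices}\\\hline
S_1&2&(2),(1,1),(2)&\mu1,\mu1,\nu2\\
S_2&2&(2),(2),(1,1)&\mu2,\nu1,\nu1\\
S_3&2&(1,1),(2),(2)&\lambda1,\lambda1,\mu2,\nu2\\
S_4&3&(2,1),(3),(2,1)&\lambda1,\nu2,\nu1\\
S_5&4&(2,2),(3,1),(3,1)&\mu1,\nu3,\nu1\\
S_6&4&(2,1,1),(3,1),(4)&\lambda1,\lambda1,\mu1,\nu4
\end{array}
\]

In these seeds, an irregular $\nu$-vertex may be \textit{split} into $\nu$-vertices of positive curvature with the same total curvature. Indeed, the Latt\`es map multiplies distances by $\sqrt s$. For large $s$, a large neighbourhood of the vertex is thus the double of a sector. Cut off the tip of this sector along a convex chain whose exterior angles are the desired multiples of $\pi/6$. All directions involved are lattice directions, so the corners can be taken at $\nu$-vertices of $\theta$. This lowers the degree by a constant $\delta$. We have $6\mid\delta$, since the irregular vertices of colours $\lambda,\mu$ are unchanged. Now apply Lemma \ref{norm} with $N=n+\delta$.

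There are tori with only regular vertices in every degree divisible by $d$. They cost $1$, which settles the case $\gcd(n,d)=1$. Assume $\gcd(n,d)>1$.

\smallskip
\textit{Genus at least two.} Take a sphere with three irregular vertices, all free. For even $n$, take the cover of degree $1$, except that we take $S_4$ if $d=6$ and $n\equiv4\pmod6$. For odd $n$, take $S_1$ if $d=6$, and the cover of type $((3,1),(3,1),(3,1))$ if $d=3$. These are seeds.

From now on $g=1$, so the total curvature is zero. Let $\Pi_\mu$ and $\Pi_\nu$ be the sums of the positive curvatures in $\mu$ and in $\nu$.

\smallskip
\textit{The case $d=3$.} If there is a leaf, the seeds just used need only two free vertices. Otherwise suppose that there are two parts $2$. The double of a strip of $k$ equilateral triangles has irregular vertices of sizes $1,2,2,1$. The two of size $2$ have the same colour if $k\equiv1\pmod3$, and different colours if $k\equiv2$. Make the leaves free, and choose $k$ in the appropriate class with $n-k$ prime.

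If no part has positive curvature, all parts are regular and a torus realizes the triple. If a single $2$ has positive curvature, the only other irregular part is a $4$. It has the same colour since $3\mid n$, so the triple is $E_n$, which is excluded.

\smallskip
\textit{The case $d\in\{4,6\}$ with $n$ even.} Let $L$ be the smallest odd part of $\lambda$, which has at least two odd parts. If $L=1$, the seeds used in genus two need only two free vertices. Let $L\geq3$. The curvature of $\lambda$ is then at most $-d(L-2)$. So the total curvature of $\mu$ and $\nu$, and a fortiori $\Pi=\Pi_\mu+\Pi_\nu$, is at least $d(L-2)$.

We apply Corollary \ref{prime} as follows. Select some irregular parts and a prime $q$ larger than their sum. Fill each colour up to $q$ with regular parts, adding a free part for the remainder. Free parts then have positive curvature. If one colour has no remainder and the total curvature exceeds $d$, we get a partial cover of degree $q$ and cost at most $1$. In colour $\lambda$ there is no remainder if we select only $L$, whose curvature is $-d(L-2)/2\geq-\Pi/2$.

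Suppose that at least $1000$ parts have positive curvature. Set aside twelve of them with the same colour and size. They give a sphere of cost $0$ whose degree $k_0$ is an even divisor of $120$. For leaves, take the cover of degree $2$ unramified in their colour. Otherwise take the Galois cover in which their size replaces the order of their colour. Now select $L$ and all the other parts of positive curvature; the total curvature is at least $\Pi/2-60>d$. Choose $q=o(n)$ with $n-q-k_0$ prime to $30$. Take the union of the two partial covers, after enlarging the sphere by Lemma \ref{norm} with $N=n-q$.

Otherwise the irregular parts are bounded in number and size. We choose a sufficiently large prime $q\leq\log^3n$ with $q\nmid n$, in a class modulo $d$ specified below, and use (S).

If $d=4$, or if $d=6$ and $n\not\equiv2\pmod6$, take $q\equiv n+1\pmod d$. Select $L$ and all irregular parts of $\mu$ and $\nu$. Both free parts are leaves. The total curvature is at least $2(L-2)+6$ for $d=4$, and at least $3(L-2)+9$ for $d=6$.

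If $d=6$ and $n\equiv2\pmod6$, take $q\equiv1\pmod6$. If $\Pi_\mu\geq4$, select $\mu1$ or $\mu2,\mu2$. The free parts are $\lambda1,\nu1$, and the total curvature is $12$. Otherwise $\Pi_\nu\geq6(L-2)-2$. Select $L$ and the parts of $\nu$ of positive curvature. With the free part $\mu1$, the total curvature is at least $\Pi_\nu+4-3(L-2)$. This exceeds $6$ unless $L=3$ and $\Pi_\nu\in\{4,5\}$. In that case use $S_4$, splitting $\nu2$ or $\nu1$.

\smallskip
\textit{The case $d=6$ with $n\equiv3\pmod6$.} Seeds of degree $2$ or $4$ are allowed. If there is a part $\mu1$, a part $\mu2$, or two parts $\lambda1$, use $S_1$, $S_2$ or $S_3$ respectively. If $\Pi_\nu\geq3$, some parts of $\nu$ of positive curvature have total curvature $3$, $4$ or $5$. We then split $S_5$, $S_1$ or $S_2$. If $\Pi_\nu=2$ and $\lambda$ has a leaf, split $S_6$.

Suppose that none of this applies. As $\lambda$ has an odd part and the total curvature is zero, $\lambda$ has exactly one leaf. So $\Pi_\mu=0$, $\Pi_\nu\leq1$, and the negative curvatures add up to $-3$ or $-4$. The curvatures of $\lambda$ and $\mu$ are $3$ and $0$ modulo $6$. Hence all the parts of negative curvature lie in $\nu$. Thus either $\nu=(9,6,\dots,6)$, or $\nu$ contains one of
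\[
(8),\qquad(7,7),\qquad(10),\qquad(9,7).
\]

Take a regular torus of degree $6j$, $j\geq2$, made of a stack of $j$ thinnest cylinders. It has straight arcs $\nu$--$\lambda$--$\nu$ which are loops, and others with distinct ends. In each of $S_2,S_4,S_5$, such an arc joins the two $\nu$-vertices. Push these arcs slightly off their midpoints and graft.

Grafting $S_4$ along a loop realizes the triple with $\nu=(9,6,\dots,6)$. Grafting $S_2$ gives tori of degree $6j+2$, whose irregular vertices are $\mu2$ together with $(8)$ or $(7,7)$. Grafting $S_5$ gives tori of degree $6j+4$, with $\mu1$ together with $(10)$ or $(9,7)$. Make the $\mu$-vertex free, and choose $j$ with $n-k$ prime.

\subsection{The polyhedral case}

The orders are $(2,3,c)$, and $|G|=12,24,60$ for $c=3,4,5$. In each colour, the parts smaller than the order have total size at most $A$, and the regular parts have total size at least $B-A$.

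A copy of $\theta$ costs $0$. By adding such copies, we see that it suffices to find a partial cover of cost at most $g$ and degree $k\leq0.49n+o(n)$, possibly empty, with $\gcd(n-k,|G|)=1$. It must leave unused regular parts of total size $t_0$ in each colour.

We use the following spherical triangles. They are on Schwarz's list \cite{S}, up to replacing two angles by their supplements. The degree of a triangle means the degree of its double.
\begin{enumerate}
\item[(i)] For each $k_0<|G|/2$ prime to $|G|$, a triangle of degree $k_0$ with one corner of each colour. The sizes are the residues of $k_0$ modulo $2,3,c$.
\item[(ii)] For $c=3,5$, a triangle of degree $|G|/4$ with a corner $\lambda1$ and corners of sizes $1,2$ in any given colour of order $3$.
\item[(iii)] For $c=5$, triangles of degrees $2,4,8,14$ with corners
\[
(\mu2,\nu1,\nu1),\quad(\mu1,\nu1,\nu3),\quad(\mu2,\nu1,\nu2),\quad(\mu1,\mu1,\nu4).
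\]
\end{enumerate}

If $g\geq2$ and $n$ is even, use a triangle (i) with all corners free. If $\gcd(n,|G|)=1$, copies of $\theta$ suffice. If $\gcd(n,|G|)=l\in\{3,5\}$, use the quotient of $X$ by a rotation of order $l$. It has degree $|G|/l$ and two irregular vertices. If $n$ is odd, $c=5$, $15\mid n$ and $g\geq2$, use a triangle (iii).

There remains $g=1$, with either $n$ even, or $n$ odd, $c=5$ and $15\mid n$. Put $h=|G|/2$. The \textit{excess} of a part $x$ in a colour of order $a$ is $e(x)=x/a-1$. By \eqref{euler}, $n=h\sum e(x)$, and the negative excesses add up to $O(A)$. So, for any set $Z$ of at most five parts,
\begin{equation}\label{exc}
h\sum_{x\in Z}e(x)\leq n+O(A).
\end{equation}
A part of positive excess satisfies $x\leq he(x)$, with two exceptions: the parts $4,5$ of $\mu,\nu$ when $c=3$, and the parts $\nu5$ when $c=4$. Suppose that these do not occur. Since $he(x)-x=(h-a)e(x)-a$, the regular parts of each colour then have total size at least
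\begin{equation}\label{supply}
(h-c)\sum_{x\in Z}e(x)-O(A).
\end{equation}
Note that $h-c\geq h/2$.

A corner of order $a$ in a doubled polygon can be enlarged by grafting copies of $\theta$. Grafting along a side adds the respective orders to its two ends. We can also graft along the double of a chord from the corner to a side not containing it. This loop develops to a simple arc from the corner to its mirror image, so the graft adds $2a$ to the corner. Thus any part $x$ congruent modulo $a$ to the size of the corner is reached with loops and at most one side. The degree increases by $he(x)+O(1)$.

Call a part \textit{usable} if it is congruent in this way to a corner of its colour in one of the triangles above, of a degree $k_0$ with $\gcd(n-k_0,|G|)=1$. With the other two corners free, it gives a partial cover of cost $1$.

\begin{lem}\label{three}
If three parts are usable, and the exceptions preceding \eqref{supply} are usable whenever they occur, then the triple is realizable.
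\end{lem}
\begin{proof}
Take a usable part of least excess $e$. Its partial cover has degree $he+O(1)$, which is at most $n/3+O(A)$ by \eqref{exc}. If $e\leq\sqrt{AB}$, this degree is $o(B)$, so there are enough regular parts. Otherwise the exceptions do not occur. Then \eqref{supply} provides regular parts of total size $3he/2-O(A)$, which is again enough.
\end{proof}

\textit{The case of even $n$.} We use (E). The partition $\lambda$ has at least two odd parts, and they are usable by (i). We need a third usable part.

If $c=4$, every odd part of $\nu$ is usable by (i). If $c=5$ and $5\mid n$, every part of $\nu$ prime to $5$ is usable by (i). In the other cases, every part prime to $3$ in a colour of order $3$ is usable, by (i) if $3\mid n$ and by (ii) otherwise. Lemma \ref{three} applies.

\smallskip
\textit{The case of odd $n$ with $c=5$ and $15\mid n$.} Here \eqref{supply} always holds, with $h-c=25$. By (iii), the parts of $\mu$ prime to $3$ and the parts of $\nu$ prime to $5$ are usable. Each of $\mu,\nu$ has either no such part or at least two. By Lemma \ref{three}, we may assume that there are at most two in all.

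We have one more construction. Two triangles of degree $1$ with a common side $\mu\nu$ form a convex quadrilateral of degree $2$, with corners $\lambda1,\mu2,\lambda1,\nu2$. Its two $\lambda$-corners can be enlarged along disjoint arcs to any two odd parts $x,x'$ of $\lambda$. This gives cost $1$ and degree $30(e(x)+e(x'))+O(1)$, congruent to $2$ modulo $60$.

If $\lambda$ has at least five odd parts, take the two smallest. The degree is at most $0.4n+O(A)$ by \eqref{exc}, and there are enough regular parts as in Lemma \ref{three}. So assume that $\lambda$ has one or three odd parts.

\textit{Suppose that $\nu$ has two parts $N\leq N'$ prime to $5$.} Then all parts of $\mu$ are multiples of $3$. Regular parts have total size at least $\max(B-A,\,50e(N)-O(A))$ in each colour. So a triangle (iii) enlarged to $N$ suffices if $30e(N)\leq0.49n$.

Otherwise, regular parts have total size at least $0.8n$ in each colour. The positive excesses of the parts other than $N,N'$ add up to at most $n/1500+O(A)$. If $\lambda$ has three odd parts, the quadrilateral suffices. So let $x$ be its only odd part.

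Let $w$ be the residue of $N$ modulo $5$, and let $\Gamma\subset G$ be a dihedral group of order $10$. Take the triangle with a corner $\nu w$ on the main axis of $\Gamma$ and two corners $\lambda1$ on the equator. It has degree $6w$. Enlarge one $\lambda$-corner to $x$ by grafting along the side joining it to the $\nu$-corner. Then enlarge the $\nu$-corner to $N$, using loops and at most one graft along its other side. The third corner, of size $1$ or $3$, is free.

This sphere costs $0$ and has degree $k'\leq0.52n+O(A)$. Its holonomy lies in $\Gamma$, so it factors through the cover $X/\Gamma\to\PP$ of degree $6$. Its monodromy group therefore lies in $\mathcal S_{k'/6}\wr\mathcal S_6$.

Add the quotient of $X$ by a rotation of order $3$, with its two vertices $\mu1$ free. The cost is now $1$. The degree is $6w+20$ modulo $60$, so we can add copies of $\theta$ until $p=n-k>0.47n$ is prime. In Step 1 of Section \ref{pf}, first match the free vertex of each copy of $\theta$ with an equal part. This does not change the monodromy. No coincidence is left, because the remaining parts of $\lambda$ are even and those of $\mu$ are multiples of $3$. Remark \ref{tame} now shows that the triple is realizable.

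\textit{Suppose finally that all parts of $\nu$ are multiples of $5$.} By (T), there is a polynomial $P$ of type $((2,2,1),(3,1,1),(5))$. We look for a cover $P\circ f$, where $f$ has degree $m=n/5$, an odd multiple of $3$. We distribute the parts among the seven vertices of $P$. A vertex of size $j$ must receive multiples of $j$ with sum $jm$. The positive excesses add up to at most $n/30+o(n)$, which bounds the following totals.
\[
\begin{array}{l|c|c}
\text{parts}&\text{bound on the total, up to }o(n)&\text{sent to}\\\hline
\text{odd parts of }\lambda&m/3&\lambda1\\
\text{even parts }>2\text{ of }\lambda&2m/3&\text{one }\lambda2\\
\text{parts of $\mu$ prime to }3&m/2&\text{one }\mu1\\
\text{other parts }>3\text{ of }\mu&m&\mu3
\end{array}
\]
Send $\nu$ to the vertex $\nu5$, and fill up with regular parts. Dividing by the sizes $j$ gives seven partitions of $m$ with $5m$ parts in all. They form a passport of genus one, and it is enough to realize it.

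Let $\alpha,\beta$ be the partitions at the two vertices $\mu1$. Between them they have at most two parts different from $3$. So the other five partitions have $\sum v\leq2m/3+1$. Merge these five into one partition $\gamma$ by Lemma \ref{merge}(1).

The triple $(\gamma,\alpha,\beta)$ has large odd degree and genus one. It is not $E_m$: either a merge took place, or $\gamma$ is the partition at $\lambda1$, which has many parts $2$. It is not in the polyhedral case with $c=5$, because two of its partitions consist almost entirely of parts $3$. So it is realizable by the cases already treated. This completes the proof of Proposition \ref{triples}, and hence of Theorem \ref{main}. \qed

\section{Open questions}\label{open}

Theorem \ref{compl} also holds in genus zero. There every component of the partial cover must be a sphere with a single free vertex. Such covers are scarce when two partitions have only a few large parts, so another idea is needed.

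\begin{que}
Does Zieve's conjecture hold in genus zero for all large $n$?
\end{que}

Large $n$ is used throughout Section \ref{appl}, both to find primes and to separate the three geometries.

\begin{que}
Does Theorem \ref{main} hold in every degree?
\end{que}

In even degree there are further exceptional families of genus one \cite{BP,Pa}. By Theorem \ref{main}, every such exception of large degree has a partition whose parts are all divisible by $2$, all by $3$, or all by $5$.

\begin{que}
What is the complete list of exceptions of genus one in large even degree?
\end{que}

\begin{thebibliography}{LSXYZ}

\bibitem[ABL]{ABL} E. Assing, V. Blomer and J. Li, \textit{Uniform Titchmarsh divisor problems}, Adv. Math. 393 (2021); arXiv:2005.13915.

\bibitem[BP]{BP} F. Baroni and C. Petronio, \textit{Solution of the Hurwitz problem with a length-2 partition}, arXiv:2305.06634.

\bibitem[BWZ]{BWZ} I. Bouw, S. Wewers and L. Zapponi, \textit{Deformation data, Belyi maps, and the local lifting problem}, arXiv:0801.1418.

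\bibitem[BT]{BT} U. Brezner and M. Temkin, \textit{Lifting problem for minimally wild covers of Berkovich curves}, J. Algebraic Geom. 29 (2020).

\bibitem[EKS]{EKS} A. Edmonds, R. Kulkarni and R. Stong, \textit{Realizability of branched coverings of surfaces}, Trans. Amer. Math. Soc. 282 (1984), 773--790.

\bibitem[FH]{FH} H. Farahat and G. Higman, \textit{The centres of symmetric group rings}, Proc. Roy. Soc. London Ser. A 250 (1959), 212--221.

\bibitem[FP]{FP} J. Fresnel and M. van der Put, \textit{Rigid analytic geometry and its applications}, Birkh\"auser, 2004.

\bibitem[GS]{GS} A. Goupil and G. Schaeffer, \textit{Factoring $n$-cycles and counting maps of given genus}, European J. Combin. 19 (1998), 819--834.

\bibitem[SGA1]{SGA} A. Grothendieck, \textit{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem[He]{He} Y. Henrio, \textit{Arbres de Hurwitz et automorphismes d'ordre $p$ des disques et des couronnes $p$-adiques formels}, preprint, 2000.

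\bibitem[LSXYZ]{LSXYZ} X. Liu, T. Sun, B. Xu, Y. Ye and Y. Zhou, \textit{Reduction of Zieve's conjecture on the Hurwitz problem to three branch points}, arXiv:2609.23663.

\bibitem[Pa]{Pa} F. Pakovich, \textit{Hurwitz existence problem and fiber products}, arXiv:2408.10874.

\bibitem[Pe]{Pe} C. Petronio, \textit{The Hurwitz existence problem for surface branched covers}, Winter Braids Lect. Notes 7 (2020).

\bibitem[S]{S} H. A. Schwarz, \textit{Ueber diejenigen F\"alle, in welchen die Gaussische hypergeometrische Reihe eine algebraische Function ihres vierten Elementes darstellt}, J. Reine Angew. Math. 75 (1873), 292--335.

\bibitem[SWZ]{SWZ} J. Song, H. Wen and Z. Zhang, \textit{The Hurwitz existence problem in prime degree}, arXiv:2609.20572.

\bibitem[T]{T} O. Tout, \textit{A general framework for the polynomiality property of the structure coefficients of double-class algebras}, arXiv preprint, April 2015.

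\bibitem[W]{W} S. Wewers, \textit{Three point covers with bad reduction}, J. Amer. Math. Soc. 16 (2003), 991--1032.

\end{thebibliography}
\end{document}
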